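\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bA}{\mathbf A}
\newcommand{\ext}{(f d\sigma)^{\vee}}

\title{Finite field restriction estimates based on the hard Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to the endpoint, the $L^2\to L^r$ extension estimates for the zero set of an arbitrary form over a finite field, and for the graph of an arbitrary form of degree at least two over a prime field. In $d$ dimensions the critical exponent is $\frac{2(d-w)}{d-w-1}$, where $w$ is the largest dimension of a subspace on which the form vanishes. No smoothness or curvature is assumed. The main tool is a bound, linear in both degrees, for the Fourier transform between two hypersurfaces, which we deduce from the hard Lefschetz theorem.
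\end{abstract}

\section{Introduction}

Mockenhaupt and Tao \cite{MT} introduced the finite field restriction problem as a model for the Euclidean one. In this model affine subspaces take over the role of Knapp examples, and one expects the $L^2$ theory of a hypersurface to be governed by the largest subspace it contains. For quadratic surfaces Lewko \cite{LewkoKak} expressed this in terms of the Witt index, and connected the problem with the polynomial method of Dvir \cite{Dvir} and Ellenberg, Oberlin and Tao \cite{EOT}. Here we show that the expectation is correct for forms of every degree.

Let $\F$ be a field with $q$ elements and $e(\cdot)$ a non-trivial additive character. Physical space $\F^d$, $d\ge2$, carries counting measure, and $\hat g(\xi)=\sum_x g(x)e(-x\cdot\xi)$. On a hypersurface $S\subseteq\F^d$ we let $d\sigma$ give mass $q^{1-d}$ to each point. This is the usual normalization for a graph, and is comparable to it whenever $|S|$ is comparable to $q^{d-1}$. Put
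\[
\ext(x)=q^{1-d}\sum_{\xi\in S}f(\xi)e(x\cdot\xi),
\]
and let $\mathcal R^*(2\to r)$ be the least constant in
\[
\|\ext\|_{L^r(\F^d,dx)}\le \mathcal R^*(2\to r)\,\|f\|_{L^2(S,d\sigma)}.
\]
If $S$ contains an affine subspace of dimension $w$, its characteristic function shows that $\mathcal R^*(2\to r)\ge q^{(d-w)/r-(d-w-1)/2}$. A bound independent of $q$ therefore requires
\begin{equation}\label{eq:nec}
r\ \ge\ r(d,w):=\frac{2(d-w)}{d-w-1}.
\end{equation}

Whether \eqref{eq:nec} is sufficient has been studied mostly for quadrics. The Stein--Tomas exponent $\frac{2d+2}{d-1}$ is sharp for paraboloids of maximal Witt index in odd dimensions \cite{MT}. Sharp estimates are also known for paraboloids in even dimensions $d\ge6$ \cite{IKL,LewkoII}, and for certain spheres and quadratic cones \cite{IKLPS,PX}. For the paraboloid in $\F^3$ with $-1$ not a square, Mockenhaupt and Tao conjectured the exponent $3$. The best published range is $r>10/3$ over prime fields, which comes from the recent Szemer\'edi--Trotter theorem of Lewko \cite{LewkoST}; see also Miao and Xie \cite{MX}. For forms of arbitrary degree, Koh and Shen \cite{KS} settled the case of cones in $\F^3$. The methods behind these results use Fourier decay and additive energy, and they do not approach the exponent $2+\frac{2}{d-1}$ that \eqref{eq:nec} predicts for a hypersurface without lines in high dimensions.

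Define the \emph{index} of a form $\phi$ in $n$ variables over $\F$ to be the largest dimension of a subspace of $\F^n$ at every point of which $\phi$ vanishes. For a non-degenerate quadratic form this is the Witt index. Our main results are the following.

\begin{theorem}\label{thm:graph}
Let $\F$ be a prime field, and let $\phi$ be a form in $d-1$ variables of degree $m\ge2$ and index $w\le d-2$. For the graph $S=\{(\xi,\phi(\xi)):\xi\in\F^{d-1}\}$ we have
\[
\mathcal R^*(2\to r)\lesssim_{d,r} m^{1/2}\qquad\text{for every } r>r(d,w).
\]
\end{theorem}

\begin{theorem}\label{thm:cone}
Let $\F$ be any finite field, and let $\phi$ be a form in $d$ variables of degree $m\ge1$ and index $w\le d-2$. For the cone $S=\{\xi\in\F^d:\phi(\xi)=0\}$ we have
\[
\mathcal R^*(2\to r)\lesssim_{d,r} m^{1/2}\qquad\text{for every } r>r(d,w).
\]
\end{theorem}

In both cases $S$ contains a subspace of dimension $w$, so the range is sharp up to its endpoint. Both estimates remain true for inhomogeneous $\phi$, with $w$ the index of the top degree part. Thus Theorem \ref{thm:cone} gives an estimate for every hypersurface whose top degree form has index at most $d-2$.

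For example, the norm form of an extension of degree $d-1\ge2$ has index $0$. Its graph over a prime field therefore satisfies the $L^2\to L^r$ estimate for all $r>\frac{2d}{d-1}$, and no set of $q^{d-1}$ points can have a lower critical exponent. When $d=3$ this graph is the Mockenhaupt--Tao paraboloid, and there an extra symmetry also yields the endpoint.

\begin{theorem}\label{thm:end}
Let $\F$ be a prime field in which $-1$ is not a square. The paraboloid in $\F^3$ satisfies $\mathcal R^*(2\to3)\lesssim1$.
\end{theorem}

All three theorems rest on the following inequality. We write $\mu_\phi(\xi)$ for the order of vanishing of a polynomial $\phi$ at $\xi$.

\begin{theorem}\label{thm:key}
Let $\phi\in\F[\xi_1,\dots,\xi_d]$ have degree $m\ge1$ and top degree part $\phi_m$. Let $P\in\overline\F[x_1,\dots,x_d]$ have degree at most $D$. If $g:\F^d\to\mathbb C$ is supported on
\[
\{x\in\F^d: P(x)=0,\ \phi_m(\nabla P(x))\ne0\},
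\]
then
\[
\sum_{\xi\in\F^d}\mu_\phi(\xi)\,|\hat g(\xi)|^2\le Dm\,q^{d-1}\sum_{x\in\F^d}|g(x)|^2 .
\]
\end{theorem}

This is an oscillatory version of the fact, central to Dvir's argument, that a line meets a hypersurface of degree $D$ not containing it in at most $D$ points. Some condition on $\nabla P$ is needed, since $P=x_1$ and $\phi=\xi_2$ would otherwise give a counterexample. The inequality is not an elementary one. With $P=x_1\cdots x_d-1$, $\phi=\xi_1\cdots\xi_d-1$ and $g$ constant on $\{P=0\}$, it is Deligne's bound $d\,q^{(d-1)/2}$ for the hyper-Kloosterman sum \cite{SGA}. It matters for us that the dependence on $D$ is linear, because $D$ will be as large as $q$.

\section{Overview of the proof}

Let $A$ be a level set of $\ext$. Up to logarithms, we must show that the $L^2$ mass of $\ext$ on $A$ is at most $|A|^{1/(d-w)}\|f\|_2^2$. Counting parameters gives a polynomial of degree about $|A|^{1/(d-w)}$ that vanishes on $A$ and depends only on $d-w$ prescribed coordinates. Varying the coordinates should produce $w+1$ independent gradients at each point. The form cannot vanish on their span, so Theorem \ref{thm:key} applies to a generic linear combination. Section \ref{sec:cover} deals with the points at which the gradients vanish.

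Theorem \ref{thm:key} asserts that a certain rational matrix $K$ has norm at most $1$. We realize its entries as intersection numbers on a variety that parameterizes a point together with a hyperplane whose Frobenius conjugate also contains the point. The bound then resembles a Hodge--Riemann inequality, as in Weil's proof of the Riemann hypothesis for curves. We do not assume any such positivity. We use only the hard Lefschetz theorem, which is a statement of non-degeneracy. Roughly, it shows that a certain number $\kappa$ is not an eigenvalue of $K\theta$, for any diagonal matrix $\theta$ with rational entries in $[0,1]$. But $\det(\kappa-K\theta)$ is affine in each entry of $\theta$. If $\|K\|$ exceeded $\kappa$, this determinant would have a rational zero.

The value of $\kappa$ obtained in this way is of order $q/D$, which is useless. However, a fiber product construction gives the same conclusion for $K^{\otimes N}$ with $\kappa$ of order $Nq/D$, and taking $N$th roots finishes the proof.

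Passing from hard Lefschetz to positivity by moving an ample class is an idea of McMullen \cite{McM}, used also in \cite{dCM,AHK} and, for blow-ups of rational linear subvarieties, by Ito \cite{Ito}. Here the affine dependence on $\theta$ lets us work with rational classes only. The use of products to remove a loss is familiar from Deligne's proof of the Weil conjectures \cite{Weil1}.

\section{Notation}

We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on the dimension and on any subscripts. We abbreviate $\|f\|_{L^2(S,d\sigma)}$ to $\|f\|_2$. Let $\Bbbk=\overline\F$, and let $\xi^{(q)}$ be the vector obtained by raising each coordinate of $\xi$ to the $q$th power. Rational points are points over $\F$.

Schemes are over $\Bbbk$, and varieties are integral. We write $H^*(X)$ for $\Q_\ell$-cohomology, with $\ell\nmid q$ and Tate twists ignored. A Cartier divisor, its line bundle, its first Chern class and their pull-backs are denoted by the same letter. If $X$ is projective of pure dimension, $\int_X$ is evaluation on its fundamental cycle. For a projective variety this identifies the top cohomology with $\Q_\ell$. The bundle of lines in $\EE$ is $\PP(\EE)$.

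\section{Background from algebraic geometry}

We use three standard facts.

\begin{enumerate}
\item[(A)] Every projective variety has an \emph{alteration}, that is, a generically finite surjection from a smooth projective variety \cite[Theorem 4.1]{dJ}. Pull-back along a surjection of smooth projective varieties is injective on cohomology.

\item[(B)] A regular closed immersion $\Lambda\subset X$ of codimension $c$, with normal bundle $\NN$, has a class $[\Lambda]\in H^{2c}_\Lambda(X)$. These classes are compatible with composition. If $X'\to X$ is a morphism such that the inverse image $\Lambda'$ is regularly immersed, with codimension $c'$ and normal bundle $\NN'$, then $[\Lambda]$ pulls back to $c_{c-c'}(\NN/\NN')[\Lambda']$. This is the excess formula \cite[\S2.3]{Riou}. For $X$ projective of pure dimension, $\int_X\gamma[\Lambda]=\int_\Lambda\gamma$.

\item[(C)] If $X$ is smooth and projective and $\rho:X\to\PP^r$ is a morphism, then $R\rho_*\Q_\ell$ is a direct sum of shifts of perverse sheaves $\mathcal P$. For each of them, the $j$th power of the hyperplane class maps $H^{-j}(\PP^r,\mathcal P)$ isomorphically onto $H^j(\PP^r,\mathcal P)$ \cite[5.4.5, 5.4.10]{BBD}. Also $H^j(U,\mathcal P)=0$ for $j>0$ and $U$ an affine open set \cite[4.1.1]{BBD}. For a general hyperplane $i:\mathbb H\to\PP^r$, the class of $\mathbb H$ gives an isomorphism $i^*\mathcal P[-2]\cong i^!\mathcal P$. This last statement is generic base change \cite[Th.\ finitude, 1.9]{SGA} applied to the universal hyperplane.
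\end{enumerate}

Our schemes will be singular, and the following device avoids resolving them. Call a class on a projective scheme $X$ \emph{negligible} if it pulls back to zero on every smooth projective variety mapping to $X$. Write $\gamma\approx\gamma'$ if $\gamma-\gamma'$ is negligible. Negligible classes form an ideal and are preserved by pull-back.

\begin{lemma}\label{lem:negl}
Let $X$ be a projective scheme and $\gamma\in H^*(X)$.
\begin{enumerate}
\item[(a)] If $\gamma$ pulls back to zero under a surjection $X'\to X$ with $X'$ projective, then $\gamma\approx0$.
\item[(b)] If $X$ is a variety and $\Delta$ is an effective Cartier divisor with $\gamma|_\Delta\approx0$, then $\Delta\gamma\approx0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given a smooth projective variety $T\to X$, take an alteration of a component of $T\times_XX'$ that surjects onto $T$, and use (A).

(b) By (a) we may assume $X$ is smooth. Then $\Delta\gamma$ is a rational combination of the Gysin images of the restrictions of $\gamma$ to alterations of the components of $\Delta$. These restrictions vanish.
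\end{proof}

The next lemma is the only place where the hard Lefschetz theorem is used.

\begin{lemma}\label{lem:HL}
Let $L$ be a line bundle on a projective scheme $X$, with a base point free linear system. Suppose that $L\gamma\approx0$.
\begin{enumerate}
\item[(a)] The restriction of $\gamma$ to a general member of the system is negligible.
\item[(b)] Suppose $X$ has pure dimension. If $\Delta$ is any member that is a Cartier divisor, then $\int_\Delta\gamma\delta=0$ for all $\delta\in H^*(\Delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $X$ by alterations of its components. By Lemma \ref{lem:negl}(a) and the projection formula, we may assume that $X$ is a smooth variety and $L\gamma=0$.

(a) Let $\rho:X\to\PP^r$ be given by the system, and split $\gamma$ into components $\gamma'\in H^j(\PP^r,\mathcal P)$ using (C). Each is killed by the hyperplane class. If $j<0$, hard Lefschetz gives $\gamma'=0$. If $j\ge0$ and $\mathbb H$ is general, multiplication by the hyperplane class factors as
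\[
H^j(\PP^r,\mathcal P)\to H^j(\mathbb H,i^*\mathcal P)\cong H^{j+2}_{\mathbb H}(\PP^r,\mathcal P)\to H^{j+2}(\PP^r,\mathcal P).
\]
The last map is injective because $H^{j+1}(\PP^r\setminus\mathbb H,\mathcal P)=0$. So $\gamma'$ restricts to zero on $\mathbb H$. By proper base change, $\gamma$ vanishes on $\rho^{-1}(\mathbb H)$.

(b) We may assume $\Delta$ is non-empty. Join it to a general member by a pencil. This gives a flat projective family over $\PP^1$, and by the proof of (a), $\gamma$ vanishes on its geometric generic fiber. The specialization map from $H^*(\Delta)$ to the cohomology of that fiber is a ring homomorphism. It is compatible with restriction from $X$ and with $\int$. Hence $\int_\Delta\gamma\delta=0$.
\end{proof}

\section{A twisted incidence variety}\label{sec:W}

The following data are fixed until the end of Section \ref{sec:key}. Let $n\ge3$ and $k=n-2$. Let $\Phi$ be an irreducible form of degree $m$ in $n$ variables over $\Bbbk$, let $Y\subset\PP^{n-1}$ be its zero set, and put $\mu=\mu_\Phi$. Let $P$ be a polynomial in $n$ variables over $\Bbbk$ of degree at most $D$. Let $A\subseteq\F^n$ be a non-empty set of zeros of $P$ such that
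\begin{equation}\label{eq:trans}
\nabla P(a)\notin\Bbbk\,\xi^{(q)}\qquad\text{for all } a\in A \text{ and } [\xi]\in Y.
\end{equation}
For $a,b\in A$ define
\[
K(a,b)=\frac1{Dmq^{n-1}}\sum_{\xi\in\F^n}\mu(\xi)\,e(\xi\cdot(a-b)).
\]
We will prove the following homogeneous form of Theorem \ref{thm:key}.

\begin{proposition}\label{prop:K}
The matrix $K$ has operator norm at most $1$.
\end{proposition}

Let $\Sigma(y)$ be the sum of $\mu(\xi)$ over the rational points $[\xi]\in Y$ with $\xi\cdot y=0$, and put $\Sigma=\Sigma(0)$. Summing over scalar multiples of $\xi$, and using $\mu(0)=m$, gives
\begin{equation}\label{eq:Krat}
Dmq^{n-1}K(a,b)=q\Sigma(a-b)-\Sigma+m.
\end{equation}
So $K$ is rational and symmetric. It is positive semidefinite by its definition.

Regard $\F^n$ as the set of rational points of $\PP^n$ with $x_0=1$. Write hyperplanes of $\PP^n$ as $H=[\xi:z]$, where $H(x)=\xi\cdot x+zx_0$. Blow up the dual projective space at all its rational points. Let $R_H$ be the exceptional divisors, $R$ their sum, and $\eta$ the hyperplane class. Let $B$ be the strict transform of the cone $\{\Phi(\xi)=0\}$. It is a variety of dimension $k+1$, and
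\[
\int_B\eta^{k+1}=m,\qquad \int_BR_H^{k+1}=(-1)^k\mu(\xi)\quad\text{for } H=[\xi:z].
\]
Including the vertex, the sum of $\mu(\xi)$ over all rational $H$ is $q\Sigma+m$.

The linear form $H$ gives a surjection $\OO^{n+1}\to\OO(\eta)$. In a chart where one coordinate of $H$ equals $1$, the coordinates of $H^{(q)}-H$ generate the ideal of the rational points. Hence $H^{(q)}$ maps the kernel of $H$ onto $\OO(q\eta-R)$. Let $\EE$ be the kernel of this second map, restricted to $B$. It has rank $k+1$ and total Chern class
\begin{equation}\label{eq:chern}
\sum_jc_j=(1+\eta)^{-1}(1+q\eta-R)^{-1}.
\end{equation}
Put $W=\PP(\EE)$, a variety of dimension $2k+1$. Let $\pi:W\to\PP^n$ be the natural map and $h=\pi^*\OO(1)$. For $a\in A$, let $\Lambda_a$ be the scheme-theoretic fiber $\pi^{-1}(a)$. Let $C_a$ be the restriction to $B$ of the strict transform of $\{H(a)=0\}$, so that $C_a=\eta-\sum_{H(a)=0}R_H$. Finally set $\nu=(-q)^km$.

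\begin{lemma}\label{lem:fiber}
The fiber $\Lambda_a$ is a variety of dimension $k$ that projects isomorphically onto $C_a$. It is regularly immersed in $W$, with class
\[
\beta_a=C_a\sum_{j=0}^kc_jh^{k-j}.
\]
Its normal bundle $\NN_a$ satisfies $\int_{\Lambda_a}c_k(\NN_a)=\nu$, and $dP(a):\NN_a\to\OO$ is surjective.
\end{lemma}

\begin{proof}
Since $a$ is rational, $H^{(q)}(a)=H(a)^q$. If $\varrho$ is a local equation for $R$, the locus where $a\in\EE$ is therefore cut out by $H(a)$ and $(H(a)^q-H(a))/\varrho$. These generate the ideal of $C_a$. So $\Lambda_a$ is a section of $\PP(\EE)$ over the Cartier divisor $C_a$. In particular it is regularly immersed, with class $C_a\,c_k\big((\EE/\OO)\otimes h\big)$, which is the stated formula.

The coordinate $\xi$ identifies $\{H(a)=0\}$ with $\PP^{n-1}$. The cone has the same multiplicity at $[\xi:z]$ as $Y$ has at $[\xi]$. Thus $C_a$ is the strict transform of $Y$ in the blow-up of $\PP^{n-1}$ at its rational points, and it is a variety.

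Because $\Lambda_a$ is a scheme-theoretic fiber, $\NN_a$ is a subbundle of the trivial bundle with fiber $T_a\PP^n=\Bbbk^n$. On $W$ we have $\xi^{(q)}\cdot(x-a)=-H(a)^q$, and the right side lies in the square of the ideal of $\Lambda_a$. Comparing ranks gives
\[
\NN_a=\ker\big(\xi^{(q)}:\OO^n\to\OO(q\eta)\big).
\]
Hence $c_k(\NN_a)=(-q\eta)^k$, and the last claim is \eqref{eq:trans}.
\end{proof}

\begin{lemma}\label{lem:alpha}
There are classes $\alpha_a\in H^{2k}(W)$, for $a\in A$, such that
\[
Dh\,\alpha_a=\beta_a,\qquad \int_{\Lambda_b}\alpha_a=\nu K(a,b)\quad\text{for all } b\in A.
\]
\end{lemma}

\begin{proof}
Write $[j]=1+q+\dots+q^{j-1}$. We have $\eta R_H=0$, and $R_HR_{H'}=0$ for $H\neq H'$. So \eqref{eq:chern} gives
\[
\eta c_j=(-1)^j[j+1]\eta^{j+1},\qquad R_Hc_j=R_H^{j+1},\qquad c_{k+1}=(-1)^{k+1}[k+2]\eta^{k+1}+R^{k+1}.
\]
It follows that
\begin{align*}
\int_BC_aC_b\,c_{k-1}&=(-1)^k\big(\Sigma(a-b)-[k]m\big),\\
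\int_BC_a\,c_k&=(-1)^k\big([k+1]m-\Sigma\big),\\
\int_Bc_{k+1}&=(-1)^{k+1}q\big([k+1]m-\Sigma\big).
\end{align*}
In particular $C_ac_k+q^{-1}c_{k+1}=0$. Define
\[
D\alpha_a=C_a\sum_{j=0}^{k-1}c_jh^{k-1-j}+q^{-1}\sum_{j=0}^kc_jh^{k-j}.
\]
The projective bundle relation $\sum_{j=0}^{k+1}c_jh^{k+1-j}=0$ gives
\[
Dh\alpha_a=\beta_a-C_ac_k-q^{-1}c_{k+1}=\beta_a .
\]
Since $h$ vanishes on $\Lambda_b$,
\[
D\int_{\Lambda_b}\alpha_a=\int_B\big(C_aC_bc_{k-1}+q^{-1}C_bc_k\big)=(-1)^kq^{-1}\big(q\Sigma(a-b)-\Sigma+m\big).
\]
By \eqref{eq:Krat} this equals $D\nu K(a,b)$.
\end{proof}

\section{Fiber products}

We now bring in the polynomial $P$, which we homogenize to a section of $Dh$.

\begin{lemma}\label{lem:pencil}
There are a projective variety $Z$, a birational morphism $Z\to W$ that is an isomorphism near each $\Lambda_a$, and a flat morphism $s:Z\to\PP^1$, with the following properties. Each $\Lambda_a$ is regularly immersed in the fiber $Z_0=s^{-1}(0)$, and $\tau=s^*\OO(1)$ satisfies $\tau\alpha_a\approx\beta_a$.
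\end{lemma}

\begin{proof}
By Lemma \ref{lem:fiber}, $P$ is locally part of a regular sequence generating the ideal of $\Lambda_a$. So $\Lambda_a$ is regularly immersed in the divisor $W_P=\{P=0\}$ of $W$. The excess bundle for $W_P\to W$ is the trivial line bundle. By (B), $Dh\alpha_a=\beta_a$ restricts to zero on $W_P$.

Let $P'$ be a general form of degree $D$. It does not vanish at any point of $A$. By Lemma \ref{lem:HL}(a), applied on $W_P$, every $\alpha_a$ is negligible on $\{P=P'=0\}$. Let $Z$ be the closure of the graph of $s=P/P'$. On $Z$, the class $Dh-\tau$ is that of an effective Cartier divisor lying over $\{P=P'=0\}$. Lemma \ref{lem:negl}(b) gives $\tau\alpha_a\approx Dh\alpha_a=\beta_a$.
\end{proof}

For $\ba=(a_1,\dots,a_N)\in A^N$, put $\Lambda_\ba=\prod_i\Lambda_{a_i}$, and let $\alpha_\ba$ be the external product of the $\alpha_{a_i}$. Let $h_i$ be the class $h$ on the $i$th factor of $Z^N$. Given automorphisms $g_1=\mathrm{id},g_2,\dots,g_N$ of $\PP^1$ fixing $0$, form the fiber product
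\[
Z_N=\{(y_1,\dots,y_N)\in Z^N: s(y_i)=g_i(s(y_1))\text{ for all } i\}.
\]
We again write $s$ for the map $s(y_1)$, and $\tau=s^*\OO(1)$. This map is flat, $Z_N$ has pure dimension $2kN+1$, and the fiber over $0$ is $Z_0^N$. Hence $\Lambda_\ba$ is regularly immersed both in that fiber and in $Z_N$. Let $\beta_\ba$ be its class in $Z_N$, and $\NN_\ba$ its normal bundle, of rank $kN+1$. Up to trivial factors in a filtration, $\NN_\ba$ agrees with $\bigoplus_i\NN_{a_i}$. Therefore
\begin{equation}\label{eq:numbers}
\int_{\Lambda_\ba}c_{kN}(\NN_\ba)=\nu^N,\qquad \int_{\Lambda_\bb}\alpha_\ba=\nu^NK^{\otimes N}(\ba,\bb).
\end{equation}

\begin{lemma}\label{lem:product}
For each $N$ the $g_i$ can be chosen so that, on $Z_N$,
\[
Dh_i\,\alpha_\ba\approx\tau\alpha_\ba\approx\beta_\ba\qquad(\ba\in A^N,\ 1\le i\le N).
\]
\end{lemma}

\begin{proof}
The first relation is pulled back from the $i$th factor. We prove the second by induction, the case $N=1$ being Lemma \ref{lem:pencil}.

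Let $T$ be the blow-up of $\PP^1\times\PP^1$ at $(0,0)$, with exceptional curve $\varepsilon$ and ruling classes $\tau,\tau'$. The system $M=\tau+\tau'-\varepsilon$ is base point free. Its general member is the strict transform of the graph of an automorphism of $\PP^1$ fixing $0$. Put
\[
\widehat Z=(Z_N\times Z)\times_{\PP^1\times\PP^1}T .
\]
By flatness, $\Lambda_\ba\times\Lambda_a\times\varepsilon$ is regularly immersed in $\widehat Z$. Let $\widehat\beta$ be its class. This subscheme is the inverse image of $\Lambda_\ba\times\Lambda_a$, and the excess bundle is $\OO_\varepsilon(1)=M|_\varepsilon$. So (B) gives $\beta_\ba\times\beta_a=M\widehat\beta$ on $\widehat Z$.

Since $M\tau=\tau\tau'$ on $T$, the inductive hypothesis gives
\[
M\tau\,(\alpha_\ba\times\alpha_a)=\tau\alpha_\ba\times\tau'\alpha_a\approx\beta_\ba\times\beta_a=M\widehat\beta .
\]
By Lemma \ref{lem:HL}(a), $\tau(\alpha_\ba\times\alpha_a)\approx\widehat\beta$ on the inverse image of a general member of $M$. That inverse image is a scheme $Z_{N+1}$. The member meets $\varepsilon$ transversally in one point, so $\widehat\beta$ restricts to $\beta_{(\ba,a)}$.
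\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:key}

Everything we need from the geometry is contained in the following statement about $K$. Put $\kappa=1+nqN/D$.

\begin{lemma}\label{lem:eigen}
Let $\bA\subseteq A^N$. For $\ba\in\bA$, let $\theta_\ba\in[0,1]\cap\Q$ and $u_\ba\in\Q$. For $\bb\in A^N$ put
\[
v_\bb=\sum_{\ba\in\bA}K^{\otimes N}(\bb,\ba)\,\theta_\ba u_\ba .
\]
If $v_\bb=\kappa u_\bb$ for all $\bb\in\bA$, then $v_\bb=0$ for all $\bb\in A^N\setminus\bA$.
\end{lemma}

\begin{proof}
Take $Z_N$ from Lemma \ref{lem:product}. Let $X$ be its blow-up along the disjoint subvarieties $\Lambda_\ba$, $\ba\in\bA$, with exceptional divisors $E_\ba=\PP(\NN_\ba)$. Since $\Lambda_\ba$ is the scheme-theoretic fiber over $\ba$, the scheme $X$ maps to the blow-up of $(\PP^n)^N$ at $\bA$, and the $E_\ba$ are pulled back from there.

\emph{An explicit class.} Let $\zeta=-E_\ba|_{E_\ba}$. By (B), on $X$ we have
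\[
\beta_\ba=[E_\ba]\sum_{j=0}^{kN}c_j(\NN_\ba)\zeta^{kN-j}.
\]
Define
\[
\gamma_\ba=[E_\ba]\sum_{j=0}^{kN-1}c_j(\NN_\ba)\zeta^{kN-1-j}.
\]
Let $\omega_\ba$ be the product of $[E_\ba]$ with the pull-back of the top degree class on $\Lambda_\ba$ that has integral $1$. By \eqref{eq:numbers},
\[
-E_\ba\gamma_\ba=\beta_\ba-\nu^N\omega_\ba,\qquad E_\bb\,\alpha_\ba=\nu^NK^{\otimes N}(\ba,\bb)\,\omega_\bb\quad(\bb\in\bA).
\]
Moreover $\gamma_\ba$ is killed by $\tau$, by each $h_i$, and by $E_\bb$ for $\bb\ne\ba$. Consider the $\Q$-divisor
\[
L=\tau+L',\qquad L'=nq\sum_ih_i-\sum_{\ba\in\bA}\theta_\ba E_\ba .
\]
Lemma \ref{lem:product} and the formulas above give
\[
L\alpha_\ba\approx\kappa\beta_\ba-\nu^N\sum_{\bb\in\bA}\theta_\bb K^{\otimes N}(\ba,\bb)\,\omega_\bb,\qquad L\gamma_\ba=\theta_\ba(\beta_\ba-\nu^N\omega_\ba).
\]
Hence the class $\gamma=\sum_{\ba\in\bA}u_\ba(\theta_\ba\alpha_\ba-\kappa\gamma_\ba)$ satisfies
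\[
L\gamma\approx\nu^N\sum_{\bb\in\bA}\theta_\bb(\kappa u_\bb-v_\bb)\,\omega_\bb=0 .
\]

\emph{Positivity of $L$.} The ideal of any subset $\bA'\subseteq\F^{nN}$ is generated by the polynomials $x_{ij}^q-x_{ij}$ and the reduced polynomial representing the characteristic function of the complement of $\bA'$. These have degree at most $nq$ in each block of variables. The $x_{ij}^q-x_{ij}$, homogenized in degree $q$, have no common zero at infinity in $(\PP^n)^N$. So $nq\sum_i h_i-\sum_{\ba\in\bA'}E_\ba$ is globally generated for every $\bA'\subseteq\bA$. If $r$ is a common denominator of the $\theta_\ba$, then $rL'$ is a sum of $r$ such bundles. Thus $rL'$ and $rL$ are globally generated.

\emph{Conclusion.} Let $\bb\in A^N\setminus\bA$. A general member $\Delta'$ of $rL'$ is a Cartier divisor disjoint from $\Lambda_\bb$, because $\Lambda_\bb$ maps to a single point of the blown-up $(\PP^n)^N$. Then $\Delta=r\{s=0\}+\Delta'$ is a member of $rL$. Near $\Lambda_\bb$ it has the same support as the fiber $\{s=0\}$, in which $\Lambda_\bb$ is regularly immersed. The class of this immersion is supported on $\Lambda_\bb$, so it defines a class $\delta\in H^{2kN}(\Delta)$. By Lemma \ref{lem:HL}(b) and \eqref{eq:numbers},
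\[
0=\int_\Delta\gamma\delta=r\int_{\Lambda_\bb}\gamma=r\nu^Nv_\bb .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K}]
Suppose $\|K\|>1$. The Schwartz--Zippel lemma with multiplicities \cite{DKSS} gives $\sum_{\xi\in\F^n}\mu(\xi)\le mq^{n-1}$. So the diagonal entries of $K$ lie in $(0,1]$, and $K$ is not diagonal. Choose $a_0\ne b_0$ with $K(b_0,a_0)\ne0$. Since $\kappa$ grows only linearly in $N$, we can choose $N$ with
\[
K(a_0,a_0)\,\|K\|^{N-1}>\kappa .
\]
Let $\bA=\{a_0\}\times A^{N-1}$, and let $K'$ be the restriction of $K^{\otimes N}$ to $\bA$. Then $\|K'\|>\kappa$.

Regard $\theta\in[0,1]^{\bA}$ as a diagonal matrix. The eigenvalues of $K'\theta$ are those of $\theta^{1/2}K'\theta^{1/2}$. The largest is continuous in $\theta$, vanishes at $\theta=0$, and exceeds $\kappa$ when $\theta$ is the identity. Raise the entries of $\theta$ from $0$ to $1$ one at a time, and consider the first step during which the largest eigenvalue reaches $\kappa$. During this step $\det(\kappa-K'\theta)$ is an affine function of the moving entry, with rational coefficients. It is non-zero at the start and vanishes somewhere in $[0,1]$, so it vanishes at a rational point.

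For this rational $\theta$, take a rational $u\ne0$ with $K'\theta u=\kappa u$. Choose $\bb'\in A^{N-1}$ with $u_{(a_0,\bb')}\ne0$. In the notation of Lemma \ref{lem:eigen},
\[
v_{(b_0,\bb')}=\frac{K(b_0,a_0)}{K(a_0,a_0)}\,v_{(a_0,\bb')}=\frac{K(b_0,a_0)}{K(a_0,a_0)}\,\kappa\,u_{(a_0,\bb')}\ne0 .
\]
This contradicts the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $n=d+1$ and $\Psi(\xi,y)=y^m\phi(\xi/y)$. Regard $P$ as a polynomial in $(x,c)\in\Bbbk^d\times\Bbbk$ that does not depend on $c$. Put $G(x,c)=g(x)e(c)$, and let $A$ be its support, which we may assume is non-empty. On $A$ we have $\Psi(\nabla P)=\phi_m(\nabla_xP)\ne0$. Since $\Psi$ has coefficients in $\F$, its zero set is preserved by Frobenius. So \eqref{eq:trans} holds for every irreducible factor $\Phi$ of $\Psi$ over $\Bbbk$.

Apply Proposition \ref{prop:K} to each factor and add. Degrees and orders of vanishing are both additive, so
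\[
\sum_{(\xi,y)\in\F^{d+1}}\mu_\Psi(\xi,y)\,|\hat G(\xi,y)|^2\le Dm\,q^{d}\sum|G|^2=Dm\,q^{d+1}\sum|g|^2 .
\]
Now $\hat G(\xi,1)=q\hat g(\xi)$ and $\mu_\Psi(\xi,1)=\mu_\phi(\xi)$. The theorem follows.
\end{proof}

\section{Covering a set by simple zeros}\label{sec:cover}

For a non-empty set $A\subseteq\F^n$, let $\deg A$ be the least degree of a non-zero polynomial vanishing on $A$. It is the same over $\F$ and over $\Bbbk$, and counting parameters gives $\deg A\lesssim|A|^{1/n}$. The case $j=1$ of the next lemma is a crude form of an inequality of Waldschmidt \cite{Wal}. The case $j=2$ is related to the multiplicity lemma of \cite{LewkoST}.

\begin{lemma}\label{lem:halve}
Let $n\ge2$ and $j\in\{1,2\}$. Let $G_1,\dots,G_j$ be non-zero polynomials in $n$ variables over $\Bbbk$, of degree at most $D$, and coprime if $j=2$. Suppose that at every point of a non-empty set $A\subseteq\F^n$, each $G_i$ vanishes to order at least $M\ge1$ as a function of the first $n-j+1$ variables. Then $\deg A\lesssim DM^{-1/j}$.
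\end{lemma}

\begin{proof}
Let $t=\deg A$. Evaluation on $A$ is injective on polynomials of degree less than $t$. So there are a subset $A'\subseteq A$ with $|A'|\ge t^n/n!$, and polynomials $\ell_a$ of degree less than $t$, with $\ell_a(b)=\delta_{ab}$ for $a,b\in A'$.

Consider the polynomials $\ell_a^M(x-a)^\beta$, where $a\in A'$ and $\beta$ is a multi-index in the first $n-j+1$ variables with $|\beta|<M$. They have degree less than $Mt$, and there are $\gtrsim t^nM^{n-j+1}$ of them. Their Taylor expansions to order $M-1$ in those variables, taken at the points of $A'$, are linearly independent. These expansions vanish for every element of the ideal $(G_1,\dots,G_j)$, so the polynomials are independent modulo this ideal.

The homogenizations of the $G_i$ form a regular sequence. By the Hilbert series of a complete intersection, polynomials of degree less than $Mt$ span a space of dimension at most $D^j(Mt)^{n-j}$ modulo the ideal. Hence $t^jM\lesssim D^j$.
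\end{proof}

\begin{lemma}\label{lem:cover}
Let $n\ge2$, and let $A\subseteq\F^n$ be non-empty.
\begin{enumerate}
\item[(a)] There are $O(\log(2+|A|))$ polynomials over $\F$, whose degrees sum to $O(|A|^{1/n})$, such that at each point of $A$ one of them vanishes and has non-zero gradient.
\item[(b)] If $\F$ is a prime field, the same holds with the gradient taken in the first $n-1$ variables only, after removing from $A$ the points of $O(|A|^{1/n})$ hyperplanes $\{x_n=c\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be a non-zero polynomial over $\F$ of degree $t=\deg A$ that vanishes on $A$. We will find $O(1)$ polynomials of degree at most $t$, and in (b) at most $t$ hyperplanes, that deal with all of $A$ except a set $A'$ which is empty or has $\deg A'\le t/2$. Iterating this proves the lemma. Let $p$ be the characteristic, and let $M$ be a large constant depending on $n$.

(a) Use the partial derivatives of $G$ of order less than $nM$. Suppose some derivative of order at most $nM$ is non-zero at $a\in A$, and take one of least order. This order is positive, so a derivative of order one less vanishes at $a$ with non-zero gradient. Let $A'$ be the set of remaining points.

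If $p>M$, then $G$ vanishes to order at least $M$ on $A'$, and Lemma \ref{lem:halve} with $j=1$ applies. If $p\le M$, write
\[
G=\sum_{\beta\in\{0,\dots,p-1\}^n}x^\beta G_\beta^p .
\]
All the derivatives $\partial^\beta G$ with $\beta$ in this range vanish on $A'$. By descending induction on $\beta$, so do all the $G_\beta$. One of them is non-zero, and it has degree at most $t/p$.

(b) If $t\ge p$, use all $p$ hyperplanes. Otherwise note that $G$ is squarefree, by minimality. Write $G=G_0(x_n)G_1$, where $G_1$ has no non-constant factor depending on $x_n$ alone. Remove the hyperplanes on which $G_0$ vanishes. If any points remain, they are zeros of $G_1$.

Since $t<p$, each irreducible factor of $G_1$ over $\Bbbk$ has a non-zero derivative in one of the first $n-1$ variables. So a general linear combination $G_2$ of $\partial_1G_1,\dots,\partial_{n-1}G_1$ is coprime to $G_1$. Now argue as in (a), using the derivatives of $G_1$ in the first $n-1$ variables. At the remaining points both $G_1$ and $G_2$ vanish to order at least $M$ in these variables, again because $t<p$. Lemma \ref{lem:halve} with $j=2$ applies.
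\end{proof}

\section{Proof of Theorems \ref{thm:graph} and \ref{thm:cone}}

In this section $\phi$ need not be homogeneous, and $w$ is the index of $\phi_m$.

\begin{proposition}\label{prop:sets}
In the setting of either theorem, every $A\subseteq\F^d$ satisfies
\[
\sum_{x\in A}|\ext(x)|^2\lesssim m\,|A|^{\frac1{d-w}}\big(\log(2+|A|)\big)^{C}\,\|f\|_2^2 ,
\]
where $C$ depends only on $d$. If $w=0$ one may take $C=0$.
\end{proposition}

\begin{proof}
Suppose first that $S=\{\phi=0\}$. By duality, Theorem \ref{thm:key} gives
\begin{equation}\label{eq:dual}
\sum_{\substack{P(x)=0\\ \phi_m(\nabla P(x))\ne0}}|\ext(x)|^2\le m\deg P\;\|f\|_2^2 .
\end{equation}
For each set $I$ of $d-w$ coordinates, apply Lemma \ref{lem:cover}(a) to the projection of $A$ onto $\F^I$. We obtain a family $\mathcal F_I$ of polynomials in these coordinates. Assign to each $a\in A$ a tuple $(P_I)_I$, with $P_I\in\mathcal F_I$, such that $P_I(a)=0$ and $\nabla P_I(a)\ne0$. There are at most $O((\log(2+|A|))^C)$ tuples.

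Let $U_a\subseteq\F^d$ be the span of the gradients $\nabla P_I(a)$. It meets every coordinate subspace $\F^I$ non-trivially. A subspace of dimension at most $w$ projects injectively onto some $w$ coordinates, and so meets the complementary $\F^I$ only in $0$. Hence $\dim U_a>w$, and $\phi_m$ does not vanish identically on $U_a$.

For a fixed tuple, take $P=\sum_Ic_IP_I$ with general coefficients $c_I\in\Bbbk$. Then $P(a)=0$ and $\phi_m(\nabla P(a))\ne0$ at every point $a$ assigned to that tuple. Also $\deg P\lesssim|A|^{1/(d-w)}$. Summing \eqref{eq:dual} over the tuples proves the claim. If $w=0$ there is only one $I$, and the degrees sum to $O(|A|^{1/d})$, so there is no logarithm.

Now let $S$ be the graph. Its equation has top degree part $-\phi_m(\xi_1,\dots,\xi_{d-1})$, since $m\ge2$. So \eqref{eq:dual} holds with the gradient taken in the first $d-1$ variables. For each set $I$ of $d-1-w$ of these variables, apply Lemma \ref{lem:cover}(b) to the projection of $A$ onto the coordinates $I\cup\{d\}$. By Plancherel's identity, each hyperplane $\{x_d=c\}$ carries mass exactly $\|f\|_2^2$. The $O(|A|^{1/(d-w)})$ removed hyperplanes therefore contribute an acceptable amount. The remaining points are treated as before, with $U_a\subseteq\F^{d-1}$.
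\end{proof}

To prove the two theorems, normalize $m\|f\|_2^2=1$ and apply Proposition \ref{prop:sets} to $A_\lambda=\{|\ext|>\lambda\}$. If this set is non-empty, then for every $\epsilon>0$,
\[
\lambda^2\lesssim_\epsilon|A_\lambda|^{-\frac{d-w-1}{d-w}+\epsilon}.
\]
Thus $|\ext|\lesssim1$, and $|A_\lambda|\lesssim_{r_1}\lambda^{-r_1}$ for every $r_1>r(d,w)$. Given $r>r(d,w)$, take $r_1$ between $r(d,w)$ and $r$, and sum over dyadic $\lambda\lesssim1$. \qed

\section{Proof of Theorem \ref{thm:end}}

Let $S$ be the graph of $Q(\xi)=\xi_1^2+\xi_2^2$, which has index $0$. Write $u=\ext$, and write points of $\F^3$ as $(x,t)$. For each $t$, the map $f\mapsto u(\cdot,t)$ is unitary. Given a polynomial $P$ over $\F$ of degree $D\ge1$, put
\[
\mathcal M(f)=\sum_{x,t}\mu_P(x,t)\,|u(x,t)|^2 .
\]
Let $\Pi_t$ be the orthogonal projection on $L^2(S,d\sigma)$ that multiplies $u(\cdot,t)$ by the characteristic function of $\{P(\cdot,t)=0\}$.

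\begin{lemma}\label{lem:slice}
If $\Pi_{t_0}f=0$ for some $t_0\in\F$, then $\mathcal M(f)\le2D\|f\|_2^2$.
\end{lemma}

\begin{proof}
We use the pseudo-conformal transformation, as in \cite{Carbery,MT}. After a translation we may take $t_0=0$. We may also assume that $P(\cdot,0)$ is not the zero polynomial, since otherwise $f=0$. The slice $t=0$ contributes nothing to $\mathcal M(f)$. For $t\ne0$, completing the square gives
\[
|u(x,t)|=\Big|(\tilde fd\sigma)^\vee\Big(\frac x{2t},-\frac1{4t}\Big)\Big|,\qquad \tilde f(y)=q\,u(y,0),\qquad\|\tilde f\|_2=\|f\|_2 .
\]
Put $\tilde P(X,T)=T^DP\big(-\frac X{2T},-\frac1{4T}\big)$. This polynomial has degree $D$, and it has the same order of vanishing as $P$ at corresponding points. The gradient of $\xi_3-Q$ at $(y,Q(y))$ is $(-2y,1)$. The top degree part of $\tilde P$ takes the value $P(y,0)$ there, and this is non-zero on the support of $\tilde f$. Now apply Theorem \ref{thm:key} with the two spaces interchanged, taking $\xi_3-Q$ in the role of $P$, and $\tilde P$ in the role of $\phi$.
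\end{proof}

We claim that there is an absolute constant $c>0$ such that
\begin{equation}\label{eq:mult}
\mathcal M(f)\le8D\|f\|_2^2\qquad\text{whenever } D\le cq .
\end{equation}
Let $\lambda$ be the maximum of $\mathcal M$ on the unit sphere, attained at $f$. Since $\mathcal M^{1/2}$ is a seminorm, Lemma \ref{lem:slice} gives
\[
\lambda^{1/2}\le\lambda^{1/2}\|\Pi_tf\|_2+(2D)^{1/2}\qquad\text{for every } t.
\]
If $\lambda>8D$, then $\|\Pi_tf\|_2\ge1/2$ for every $t$. So $u$ has mass at least $q/4$ on $\{P=0\}$. This set has at most $Dq^2$ points, and Proposition \ref{prop:sets} with $w=0$ gives $q\lesssim(Dq^2)^{1/3}$. This is false if $c$ is small, which proves \eqref{eq:mult}.

We finish with the method of multiplicities, as in \cite{EOT}. Let $\omega\ge0$ be a function on $\F^3$ with $\|\omega\|_{L^3}=cq/2$. Vanishing to order $\lfloor\omega\rfloor$ at every point imposes at most $\|\omega\|_{L^3}^3$ linear conditions. So some non-zero $P$ of degree at most $cq$ has $\mu_P\ge\lfloor\omega\rfloor$. By Plancherel's identity and \eqref{eq:mult}, which is trivial for constant $P$,
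\[
\sum\omega|u|^2\le\sum|u|^2+\mathcal M(f)\le(1+8c)\,q\,\|f\|_2^2\lesssim\|\omega\|_{L^3}\|f\|_2^2 .
\]
By homogeneity this holds for every $\omega\ge0$. Taking $\omega=|u|$ gives $\|u\|_{L^3}\lesssim\|f\|_2$. \qed

\section{Further remarks}

\begin{enumerate}
\item We do not obtain the endpoint $r=r(d,w)$ in general. When $w=0$, Proposition \ref{prop:sets} gives the weak type estimate there. A natural route to the strong estimate would be a version of Theorem \ref{thm:key} in which multiple zeros of $P$ are counted with their multiplicities.

\item The restriction to prime fields in Theorem \ref{thm:graph} enters only through Lemma \ref{lem:cover}(b). That statement fails over large fields of fixed characteristic $p$, for instance on the curve $x_2=x_1^p$.

\item For inhomogeneous $\phi$, the index of $\phi_m$ can exceed the largest dimension of an affine subspace contained in $S$. Our exponent may then not be optimal. We do not know whether \eqref{eq:nec} is sufficient for every hypersurface of bounded degree.

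\item The argument is confined to hypersurfaces. In higher codimension Lemma \ref{lem:alpha} would involve a higher power of $h$, and Lemma \ref{lem:pencil} would not give the relation needed in Lemma \ref{lem:product}.
\end{enumerate}

\section{Summary of progress on the $L^2$ restriction problem}

The table lists ranges of $r$ for which $\mathcal R^*(2\to r)$ is bounded independently of the field. The last column applies to prime fields, except in the two rows on cones, where it applies to all finite fields.

\begin{center}
\begin{tabular}{|l|l|l|}\hline
Surface & Earlier range & This paper\\ \hline
Paraboloid, $d=3$, $-1$ not a square & $r>10/3$ \cite{LewkoST} & $r\ge3$ (sharp)\\ \hline
Paraboloid, $d=7,11,\dots$, $-1$ not a square & $r\ge\frac{2d+4}{d}$ \cite{KPV} & $r>\frac{2d+6}{d+1}$\\ \hline
Paraboloid, $d\ge6$ even & $r\ge\frac{2d+4}{d}$ \cite{IKL,LewkoII} & $r>\frac{2d+4}{d}$\\ \hline
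Cone in $\F^3$ containing no plane & $r\ge4$ \cite{KS} & $r>4$\\ \hline
Graph of any form of index $w$ & & $r>r(d,w)$\\ \hline
Cone of any form of index $w$ & & $r>r(d,w)$\\ \hline
\end{tabular}
\end{center}

\end{document}
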